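\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,enumitem,hyperref}
\usepackage[margin=3cm]{geometry}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyr}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyr}{"58}
\setlist[enumerate]{leftmargin=*,label=\upshape(\arabic*)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\inv}{inv}\DeclareMathOperator{\aug}{aug}
\DeclareMathOperator{\cyc}{cyc}\DeclareMathOperator{\Pic}{Pic}
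\DeclareMathOperator{\BM}{BM}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\bA}{\mathbb A}
\newcommand{\cS}{\mathcal S}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}\newcommand{\cD}{\mathcal D}\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}\newcommand{\cH}{\mathcal H}
\newcommand{\bfm}{\mathbf m}\newcommand{\bfa}{\mathbf a}

\begin{document}
\title{Hasse principle for Kummer varieties and higher descents in twist families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, conditionally on finiteness of Shafarevich--Tate groups, that a Kummer variety over a number field has rational points whenever its Brauer--Manin set contains a point of odd parity. The underlying abelian variety may be any one whose endomorphism algebra is a product of totally real fields. Nothing is assumed about the $2$-covering, the reduction, or the Galois action on torsion points. The proof rests on a way of controlling $2$-descents of all orders in a suitably chosen quadratic twist.
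\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Higher descents}
Let $A$ be an abelian variety of dimension at least $2$ over a number field $k$, and let $\zeta\in H^1(k,A[2])$. For each $d\in k^\times$, the class $\zeta$ defines a $2$-covering $Y_d$ of the quadratic twist $A_d$, and multiplication by $-1$ induces an involution of $Y_d$. Let $\widetilde Y_d$ be the blow up of its fixed points. The quotient of $\widetilde Y_d$ by the involution does not depend on $d$. It is the \emph{Kummer variety} $X$ attached to $\zeta$, a K3 surface when $\dim A=2$.

Every rational point of $X$ lifts to some $\widetilde Y_d$, and so gives a twist in which $\zeta$ survives all higher $2$-descents. Smith \cite{Smith} has shown how to control such descents for a random twist. However, the $d$ for which $Y_d$ is everywhere locally soluble typically have density $0$, and they share the Selmer element $\zeta$. Bartel and Morgan \cite{BM25} found the distribution of $2$-Selmer groups in families of this kind, for suitable $A/\Q$ with rational $2$-torsion. They raised the prospect of a theorem on Kummer varieties that holds over every number field, allows a general Galois action on $A[2]$, and takes higher descents into account. We prove an existence theorem with these three features.

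For a finite set $\Sigma$ of places of $k$ and $b\in\prod_{v\in\Sigma}k_v^\times/k_v^{\times2}$, let $\cF^b$ be the set of $d\in k^\times$ with image $b$.

\begin{condition}\label{cond:BM}
There is a point $(x_v)\in X(\bA_k)$, orthogonal to $\Br(X)[2^\infty]$, such that $x_v$ lifts to $\widetilde Y_{b_v}(k_v)$ for all $v\in\Sigma$.
\end{condition}

If $X(\bA_k)^{\Br}\neq\emptyset$, then for every $\Sigma$ this holds for some $b$. Our first result, proven in Sections \ref{sec:BM} and \ref{sec:kummer}, identifies the Brauer--Manin obstruction on $X$ with the totality of the higher $2$-descents. It is unconditional, and $A$ is arbitrary.

\begin{theorem}\label{thm:descent}
Condition \ref{cond:BM} holds if and only if for every $n\geq0$ there exists $d\in\cF^b$ such that the class of $Y_d$ lies in $2^n\Sha(A_d/k)$.
\end{theorem}

\subsection{Hasse principle for Kummer varieties}
To obtain a rational point we need one $d$ that works for all $n$. Let $\End A$ be the ring of endomorphisms defined over $k$. Suppose that $\End A\otimes\Q$ is a product of totally real fields, and write $\End A\otimes\Q_2=\prod_iF_i$ with fields $F_i$. This algebra acts on $\Q\otimes\varprojlim_n\Sel_{2^n}(A_d/k)$, whose dimension over $\Q_2$ is the $2^\infty$-Selmer corank $\rk_2(A_d/k)$.

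\begin{condition}\label{cond:odd}
For all $d\in\cF^b$ and all $i$, the $i$-th component of $\Q\otimes\varprojlim_n\Sel_{2^n}(A_d/k)$ has odd dimension over $F_i$.
\end{condition}

The following is our main result. It is proven in Section \ref{sec:kummer}.

\begin{theorem}\label{thm:main}
Suppose that $\End A\otimes\Q$ is a product of totally real fields, and that $b$ satisfies Conditions \ref{cond:BM} and \ref{cond:odd}. Then there are infinitely many $d\in\cF^b$, modulo squares, such that $\rk_2(A_d/k)=\rk\End A$ and the class of $Y_d$ lies in the maximal divisible subgroup of $\Sha(A_d/k)$.
\end{theorem}

\begin{corollary}\label{cor:points}
Under the hypotheses of Theorem \ref{thm:main}, suppose that $\Sha(A_d/k)[2^\infty]$ is finite whenever $\rk_2(A_d/k)=\rk\End A$. Then $X(k)$ is Zariski dense in $X$.
\end{corollary}

The basic case is that of a product of pairwise non-isogenous principally polarised abelian varieties $A_i$ with $\End A_i=\Z$, with $\Sigma$ containing the places above $2$ and $\infty$ and those of bad reduction. Condition \ref{cond:odd} then says that each $\rk_2(A_{i,d}/k)$ is odd. By work of Morgan \cite[\S10]{Mor19}, these parities depend only on $b$. So in this case the two conditions are also necessary: granting finiteness, they hold \emph{if and only if} there is a $d\in\cF^b$ such that $Y_d(k)\neq\emptyset$ and every $A_{i,d}$ has rank $1$.

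Skorobogatov \cite{Sko09} conjectured that the Brauer--Manin obstruction is the only one on K3 surfaces. Earlier results on Kummer varieties are due to Skorobogatov--Swinnerton-Dyer \cite{SSD}, Harpaz--Skorobogatov \cite{HS}, Harpaz \cite{Harpaz}, Morgan \cite{Mor25}, Morgan--Skorobogatov \cite{MS} and Bartel--Morgan \cite{BM25,BM26}. The last of these papers is the first to allow real multiplication. All of them assume finiteness and construct a twist of the smallest positive rank. They impose conditions on the Galois action on the torsion and on the bad places, which allow the descent to stop after one or two steps. Harpaz's theorem involves the algebraic Brauer group. To our knowledge, Theorem \ref{thm:main} is the first result of this type to accommodate transcendental obstructions.

We do not prove Skorobogatov's conjecture for all Kummer surfaces. In the basic case, if no $b$ satisfies both conditions, then a twist with $Y_d(k)$ Zariski dense must have a factor of rank at least $2$, and our method does not reach such twists. Unlike \cite{BM25}, we also do not count the twists that we find.

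\subsection{Hasse principle for Kummer surfaces of product type}
In Section \ref{sec:product} we deduce the following.

\begin{corollary}\label{cor:product}
Let $f_1,f_2\in\Z[x]$ be separable quartics such that the Jacobians $E_i$ of the curves $y^2=f_i(x)$ are not isogenous over $\Q$. Let $X$ be the Kummer surface $z^2=f_1(x_1)f_2(x_2)$, and let $\Sigma$ contain $2$, $\infty$ and the bad primes of $E_1$ and $E_2$. Assume that $\Sha(E_{i,d}/\Q)[2^\infty]$ is finite whenever $\rk_2(E_{i,d}/\Q)=1$. Then $X(\Q)$ is Zariski dense in each of the following cases.
\begin{enumerate}
\item There are $b$ satisfying Condition \ref{cond:BM} and $d\in\cF^b$ such that $E_{1,d}$ and $E_{2,d}$ have root number $-1$.
\item We have $X(\bA_\Q)^{\Br}\neq\emptyset$, and there are primes $p_1,p_2>3$ such that, for $\{i,j\}=\{1,2\}$, the discriminant of $f_i$ has valuation $1$ at $p_i$ and $0$ at $p_j$, and $f_i$ has no root in $\mathbb P^1(\F_{p_j})$.
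\end{enumerate}
\end{corollary}

A proof of this finiteness assumption has been announced in \cite{OAI}. Colliot-Th\'el\`ene and Skorobogatov \cite{CTS26} use it to make the results of \cite{SSD,HS,Harpaz} on these surfaces unconditional, and it does the same for Corollary \ref{cor:product}.

\subsection{Strategy of proof of Theorem \ref{thm:main}}
In Section \ref{sec:BM} we use Harari's fibration method \cite{Harari} to lift $\zeta$ to a class $x\in H^1(k,A_d[2^N])$ that satisfies the Selmer conditions away from a set of totally split primes. The transcendental part of Condition \ref{cond:BM} gives a quadratic relation among the local components at those primes. In Section \ref{sec:surgery} this relation lets us trade them for primes at which $x$ kills a Frobenius element. We call this operation surgery, after its analogue for $3$-manifolds. It leaves enough freedom to make the rest of the Selmer group small.

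If a quadratic character $\psi$ ramifies at the new primes, then their local conditions become Selmer conditions for the twist by $\psi$. The difficulty is to carry $x$ over to that twist. We reduce this to a universal problem, the construction of a \emph{reflection cocycle} with no superfluous ramification. Our main technical result, Theorem \ref{thm:reflection}, solves it by pushing the superfluous ramification from $2^nR$ into $2^{n+1}R$, where $R$ is a group ring. At each stage there is a defect that we cannot predict. We therefore use surgery to prepare one candidate for every possible defect, and apply the inductive hypothesis once, over a field that splits all the candidates. The resulting error is the same for each of them, so for one of them it cancels.

The principle that one should compare twists, since the higher descent of a single twist is inaccessible, is Smith's \cite{Smith}. Auxiliary primes with trivial Frobenius go back to Scholz, Reichardt and Shafarevich. For a related use of Smith's ideas in embedding problems see Demeio \cite{Demeio}. Our only analytic input is the Chebotarev density theorem.

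\subsection{Notation}
We write $G$ for the absolute Galois group of $k$ and $\cyc$ for the $2$-adic cyclotomic character. We set $\mu=\mu_{2^\infty}$ and $M^\vee=\Hom(M,\mu)$. The letter $S$ denotes a finite set of places containing those above $2$ and $\infty$, and $G_S$ is the Galois group of the maximal extension unramified outside $S$. A class is \emph{trivial on $S$} if its restriction to each place of $S$ vanishes. A field \emph{splits} a cocycle if the cocycle and the action on its module factor through the Galois group of that field. Split primes are completely split. A bar on a module or a cocycle denotes reduction modulo $2$.

\section{Preliminaries on Galois cohomology}\label{sec:prelim}
Throughout Sections \ref{sec:prelim}--\ref{sec:reflection}, let $\Lambda=\Z/2^N\Z$, and let $L/k$ be a finite Galois extension containing $\mu_{2^c}$, where $c$ is large in a sense explained in Section \ref{sec:marked}. Let $\Gamma=\Gal(L/k)$ and $R=\Lambda[\Gamma]$, and let $I$ be the kernel of the augmentation $\aug\colon R\to\Lambda$. Modules over $R$ are finite left modules. For a character $\psi\colon G\to\{\pm1\}$, we write $M^\psi$ for the twist of $M$, and $L(\psi)$ for the field cut out by $\psi$ over $L$. If $u$ is a cocycle in $R^\psi$ and $m\in M$, then $um$ is a cocycle in $M^\psi$.

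\subsection{Even matrices}
The rule $g^*=\cyc(g)g^{-1}$ defines an anti-involution of $R$, and $J^*$ denotes the conjugate transpose of a matrix $J$. The pairing $R^\psi\times M^\psi\to M$, $(r,m)\mapsto r^*m$, transforms under $G$ by $\cyc$. Taking $M=R$ and the coefficient of $1$, we identify $R^\psi$ with its dual.

We call a square matrix \emph{even} if it has the form $J+J^*+\Xi$ with $\Xi$ a diagonal matrix over $\Lambda$. If $E$ is even, then so is every $J^*EJ$. Let $\cW(M)$ be the largest quotient of $\wedge^2M$ on which $G$ acts by $\cyc$. For columns $\bfm,\bfa\in M^s$ put $[\bfm,\bfa]=\sum_jm_j\wedge a_j\in\cW(M)$. We have $[J\bfm,\bfa]=[\bfm,J^*\bfa]$.

\begin{lemma}\label{lem:even}
If $\bfm=E\bfa$ with $E$ even, then $[\bfm,\bfa]=0$. The converse holds if the entries of $\bfa$ generate $M$.
\end{lemma}
\begin{proof}
The first assertion follows from the last identity. For rows $u,v\in R^s$, the map $u\otimes v\mapsto v^*u$ identifies $R^s\otimes R^s$, modulo the relations $ru\otimes v=u\otimes r^*v$, with the group of $s\times s$ matrices. So if $\bfa$ generates $M$, then by right exactness the kernel of $J\mapsto[J\bfa,\bfa]$ is generated by the matrices $u^*u$, together with the $v^*u$ and $u^*v$ for which $u\bfa=0$. Each of these is the sum of an even matrix and a matrix that kills $\bfa$. Apply this to any $J$ with $\bfm=J\bfa$.
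\end{proof}

The same proof applies when $M$ is the $2$-adic Tate module of an abelian variety, $R$ is the $\Z_2$-algebra generated by $G$ in $\End M$, and $*$ is the adjoint for a polarisation.

\subsection{Marked primes}\label{sec:marked}
A \emph{marking} of a place $v$ is a choice of decomposition group $G_v\subset G$. If $v=p$ is an odd prime, it also includes a Frobenius lift $\sigma_p$ and a generator $\tau_p$ of a Sylow pro-$2$ subgroup of inertia. All our places are marked. We normalise the $\tau_p$ by means of a fixed generator of $\Z_2(1)$, with the sign that makes \eqref{eq:local} hold. When new primes are added to a set $S$, we allow ourselves to conjugate the markings of the places in $S$ by elements of $\ker(G\to G_S)$. This changes nothing that is unramified outside $S$. For a set $Q$ of primes and a cocycle $x$, we write $x(\tau_Q)$ and $x(\sigma_Q)$ for the columns of values.

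Suppose that $\sigma_p$ acts trivially on $L(\psi)$. Following Mazur and Rubin \cite{MR}, we call a cocycle $x$ in $M^\psi$ \emph{transverse} at $p$ if $x(\sigma_p)=0$. This depends only on the class of $x$. For a set $P$ of such primes, let $\cS_{S,P}(M^\psi)$ be the group of classes in $H^1(G_{S\cup P},M^\psi)$ that are transverse at $P$. By Shapiro's lemma, $\cS_{S,P}(\bar R)$ is the group of quadratic characters of $G_L$ that are unramified outside $S\cup P$ and kill all conjugates of $\sigma_p$ for $p\in P$.

The norm of such a prime is $1$ modulo $2^c$. In each finite group that we use, the image of $\tau_p$ and its lifts will have order bounded in terms of $N$ and of the integers $n,\nu$ of Theorem \ref{thm:reflection}. \emph{We always assume that $2^c$ exceeds these bounds.} The tame relation then says only that the images of $\sigma_p$ and $\tau_p$ commute. This has three consequences.
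\begin{enumerate}
\item The value of a transverse local cocycle on $\tau_p$ is arbitrary. We write $\mathbf 1_p\in H^1(k_p,\bar R)$ for the transverse class with value $1$.
\item A homomorphism from $G_p$ that kills $\sigma_p$ lifts through the group extensions that we consider. Applied to a Heisenberg group, this shows that transverse classes have trivial cup product. By counting, the transverse subgroups of a module and of its dual are exact annihilators.
\item If $G_p$ acts trivially on a central extension of $M$, then the invariant of the obstruction to lifting $x\colon G_p\to M$ is the commutator of lifts of $x(\tau_p)$ and $x(\sigma_p)$. In particular, if $p$ splits in $L(\psi)$, then
\begin{equation}\label{eq:local}
\inv_p(x\cup y)=\langle x(\tau_p),y(\sigma_p)\rangle-\langle x(\sigma_p),y(\tau_p)\rangle.
\end{equation}
\end{enumerate}

\subsection{Reciprocity}
The local invariants of a class in $H^2(k,M')$, taken in the largest quotient of $M'$ on which $G$ acts by $\cyc$, sum to zero. Thus if $u\in H^1(k,R^\psi)$ and $x\in H^1(k,M^\psi)$ have trivial local cup products outside a set $Q$ of primes split in $L(\psi)$, then
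\begin{equation}\label{eq:recip}
u(\tau_Q)^*x(\sigma_Q)=u(\sigma_Q)^*x(\tau_Q).
\end{equation}
As in the work of Poonen and Rains \cite{PR}, theta groups give quadratic refinements.

\begin{lemma}\label{lem:spin}
Let $Q$ be a finite set of primes split in $L(\psi)$. For $q\in Q$ let $u_q\in H^1(k,R^\psi)$ satisfy $u_q(\tau_q)=1$ and be unramified at the rest of $Q$. Suppose that at each place outside $Q$ the $u_q$ are all trivial, all unramified, or all transverse. Then the matrix $U$ with columns $u_q(\sigma_Q)$ is even.
\end{lemma}
\begin{proof}
By \eqref{eq:recip} we have $U=U^*$, so it remains to treat the diagonal. Consider the largest nilpotent group of class $2$ generated by elements $e_\gamma$, $\gamma\in\Gamma$, of order $2^N$, with $G$ acting by $ge_\gamma=e_{g\gamma}^{\psi(g)}$. It is a central extension of $R^\psi$ by $\wedge^2R$. The obstruction to lifting $u_q$ vanishes away from $q$, and has invariant $[1,u_q(\sigma_q)]$ at $q$. So this element is $0$, and Lemma \ref{lem:even} applies.
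\end{proof}

\subsection{Duality}
Let $M$ be a finite $G_S$-module of $2$-power order and let $\kappa\in Z^2(G_S,M)$ be normalised. For $v\in S$ let $t_v\in C^1(G_v,M)$ satisfy $dt_v=\kappa$. For $\eta\in H^1(G_S,M^\vee)$, choose a cochain $\epsilon$ with values in the $S$-units such that $d\epsilon=\kappa\cup\eta$, and put
\[
o(\eta)=\sum_{v\in S}\inv_v(t_v\cup\eta-\epsilon).
\]
The functional $o$ is natural in $M$. Let $K/k$ be a finite Galois extension that splits $M$, $M^\vee$ and $\kappa$.

\begin{lemma}\label{lem:PT}
Let $\cL_v\subset H^1(k_v,M)$, $v\in S$, be subgroups, and let $H\subset H^1(G_S,M^\vee)$ be the group of classes annihilating all of them. Let $Q$ be a finite set of primes outside $S$ that split in $K$, and let $m_q\in M$ satisfy
\[
o(\eta)+\sum_{q\in Q}\langle m_q,\eta(\sigma_q)\rangle=0\quad\text{for all }\eta\in H.
\]
Then there is $t\in C^1(G_{S\cup Q},M)$ with $dt=\kappa$, with $t-t_v\in\cL_v$ for $v\in S$, and with $t(\tau_q)=m_q$ for $q\in Q$. Such $Q$ and $m_q$ exist if $o$ kills every class in $H$ that vanishes on $G_K$.
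\end{lemma}
\begin{proof}
The pair $(\kappa,(t_v))$ defines a class in $H^2_c(G_S,M)$. Poitou--Tate duality identifies this group with the dual of $H^1(G_S,M^\vee)$, and the class with $o$; see \cite[Chapter 5]{Nek}. Apply this to $S\cup Q$, taking for $t_q$ a homomorphism with $t_q(\tau_q)=m_q$. By hypothesis the resulting functional kills $H$. It can therefore be made zero by changing the $t_v$ by elements of $\cL_v$ and the $t_q$ by unramified classes. The last assertion follows from the Chebotarev density theorem.
\end{proof}

\section{Surgery}\label{sec:surgery}
In this section $\psi$ is a possibly trivial quadratic character, and $K=L(\psi)$ is unramified outside $S$.

\subsection{Primes with prescribed linking}
For $v\in S$, let $\cL_v\subset H^1(k_v,R^\psi)$ be the zero subgroup or, where these are defined, the unramified or the transverse subgroup. A \emph{type} is an element of $\prod_v\cL_v$ that is orthogonal to $H^1(K/k,R^\psi)$. For trivial $\psi$ the last condition is empty. The density argument in the next proof is taken from the doubling method of Khare, Larsen and Ramakrishna \cite{KLR}.

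\begin{proposition}\label{prop:link}
One can attach to each type $\lambda$ an element $a(\lambda)\in R$ with the following property. Let $\lambda_1,\dots,\lambda_r$ be types, and let $D=D^*$ be an $r\times r$ matrix with $D_{ii}\in a(\lambda_i)+a(\lambda_i)^*+\Lambda$. Then there are distinct primes $p_i\notin S$, split in $K$, and classes $u_i\in H^1(G_{S\cup\{p_i\}},R^\psi)$ restricting to $\lambda_i$ on $S$, such that $u_i(\tau_{p_i})=1$ and $u_j(\sigma_{p_i})=D_{ij}$.
\end{proposition}
\begin{proof}
For each prime $\mathfrak p$ of $K$ that is split over $k$, fix a compatible marking of the prime below it. Every functional on $H^1(G_S,R^\psi)/H^1(K/k,R^\psi)$ has the form $\eta\mapsto\langle1,\eta(g)\rangle$ with $g\in G_K$, because $\eta(G_K)$ is a left ideal. So by Lemma \ref{lem:PT}, for each type $\lambda$ there is a set of $\mathfrak p$ of positive density for which there is a class $u_{\mathfrak p}$ that restricts to $\lambda$, has $u_{\mathfrak p}(\tau_{\mathfrak p})=1$, and is otherwise unramified outside $S$. On some subset $\mathcal P_\lambda$ of positive upper density, $u_{\mathfrak p}(\sigma_{\mathfrak p})$ is constant. By Lemma \ref{lem:spin} the constant lies in $a(\lambda)+a(\lambda)^*+\Lambda$ for some $a(\lambda)$.

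Let $\mathcal P$ be any set of positive upper density and let $\ell\in R$. We claim that for all but finitely many $\mathfrak p\in\mathcal P_\lambda$, the set of $\mathfrak p'\in\mathcal P$ with $u_{\mathfrak p}(\sigma_{\mathfrak p'})=\ell$ has positive upper density. Suppose that there are $j$ exceptions, above distinct primes of $k$. The corresponding homomorphism $G_K\to R^j$ is surjective, as one sees on inertia groups. Hence $\mathcal P$ has upper density at most $(1-1/\#R)^j$, which bounds $j$.

Now choose $p_1,p_2,\dots$ in turn. At each step use the claim to shrink the sets from which the later primes are drawn, so that $u_j(\sigma_{p_i})=D_{ij}$ for $i>j$. For $i<j$ the equality follows from Lemma \ref{lem:spin}. For $i=j$ we obtain it by multiplying $\sigma_{p_i}$ by a power of $\tau_{p_i}$.
\end{proof}

\subsection{Changing local components}
\begin{proposition}\label{prop:surgery}
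Let $B\subset S$ be a set of odd primes split in $K$, let $E$ be an even matrix indexed by $B$, and let $\gamma$ be one of the maps
\[
(\bfm,\bfa)\mapsto(\bfm-E\bfa,\bfa),\qquad(\bfm,\bfa)\mapsto(\bfm,\bfa-E\bfm).
\]
Then there are a finite set $P$ of primes split in $K$ and, for all $R$-modules $M$, isomorphisms
\[
H^1(G_S,M^\psi)\to\cS_{S,P}(M^\psi),\qquad x\mapsto x^\sharp,
\]
such that $(x^\sharp(\tau_B),x^\sharp(\sigma_B))=\gamma(x(\tau_B),x(\sigma_B))$. They have the form $x^\sharp=x+\sum u_im_i$, where the $u_i$ are fixed cocycles in $R^\psi$ that are trivial on $S\setminus B$, and the $m_i$ are fixed $R$-linear combinations of the entries of $x(\tau_B)$ and $x(\sigma_B)$.
\end{proposition}
\begin{proof}
We treat the first map. For the second, use unramified types in place of transverse ones. For a column $\theta\in R^B$, let $\lambda(\theta)$ be zero outside $B$ and transverse on $B$, with value $\theta$ on $\tau_B$. This is a type. Suppose that $P=\{p_i\}$, the $u_i$ and an invertible $D$ are as in Proposition \ref{prop:link}, for the types given by the columns of a matrix $\Theta$.

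Every class in $H^1(G_{S\cup P},M^\psi)$ is uniquely of the form $x+\sum u_im_i$ with $x\in H^1(G_S,M^\psi)$. By \eqref{eq:recip} we have $x(\sigma_P)=-\Theta^*x(\sigma_B)$. So the class is transverse at $P$ exactly when $(m_i)=D^{-1}\Theta^*x(\sigma_B)$. Its value on $\tau_B$ is then $x(\tau_B)+\Theta D^{-1}\Theta^*x(\sigma_B)$. It remains to arrange that $\Theta D^{-1}\Theta^*=-E$.

View $D$ as the Gram matrix of a hermitian form on a free right module, and $\Theta$ as a linear map on that module. Then $\Theta D^{-1}\Theta^*$ does not depend on the basis. If $-E=J+J^*+\Xi$, it has the required value for
\[
D=\begin{pmatrix}0&1\\1&-\Xi\end{pmatrix},\qquad\Theta=(1\ \ J).
\]
To correct the diagonal of $D$, adjoin for each basis vector $f$ an orthogonal hyperbolic plane, with basis $h,h'$, on which $\Theta$ vanishes. Use the basis
\[
f+h+h'a(\lambda(\Theta f)),\qquad h+h'a(0),\qquad h+h'(a(0)+1).
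\]
Its Gram matrix satisfies the hypothesis of Proposition \ref{prop:link}.
\end{proof}

\section{Reflection cocycles}\label{sec:reflection}
\subsection{Setup}
For a quadratic character $\psi$, the function $\tilde\psi=(1-\psi)/2$, with values $0$ and $1$, is a cocycle in $\Lambda^\psi$. A \emph{reflection cocycle} for $\psi$ is a cocycle $W\colon G\to R^\psi$ with $\aug W=\tilde\psi$. It transports every cocycle split by $L$ to the twist by $\psi$, as follows.

\begin{lemma}\label{lem:star}
Let $W$ be a reflection cocycle for $\psi$, let $x\in Z^1(\Gamma,M)$, and let $m\in M$. Define a $\Lambda$-linear map $\xi\colon R\to M$ by $\xi(g)=2x(g)+gm$, and put $x*_mW=\psi x+\xi\circ W$.
\begin{enumerate}
\item The function $x*_mW$ is a cocycle in $M^\psi$, congruent to $x+Wm$ modulo $2$. It is transverse wherever $W$ is.
\item If $\psi$ is trivial on $G_v$ and $W|_{G_v}$ is the coboundary of an element of $I$, then $x*_mW$ and $x$ have the same class at $v$.
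\item Suppose that $W$ is transverse at $p$, that $\bar W$ restricts to $\mathbf 1_p$, that $\psi(\tau_p)=-1$, and that $\tau_p$ acts on $M$ as $-1$. Then there is a unique $m$ for which $x*_mW$ vanishes on $G_p$, and $m\equiv x(\tau_p)$ modulo $2$. If $x$ is a reflection cocycle for a subfield of $L$, then so is $x*_mW$ for this $m$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\xi(gr)=2\aug(r)x(g)+g\xi(r)$. Together with $\psi+2\tilde\psi=1$, this gives (1). It also shows that $\xi$ is equivariant on $I$, which gives (2). In (3), the element $W(\tau_p)$ acts on $M$ as $1$ modulo $2$, hence invertibly, and the assertions about $m$ follow. Finally, suppose that $\aug x=\tilde\chi$. The cocycle $\tilde\chi*_1W=\widetilde{\chi\psi}$ vanishes on $G_p$. By uniqueness $\aug m=1$, so $\aug(x*_mW)=\widetilde{\chi\psi}$.
\end{proof}

\begin{lemma}\label{lem:theta}
Let $W$ be a reflection cocycle modulo $2^{N+1}$, and let $Q$ be a finite set of primes split in $L(\psi)$. Suppose that at each place outside $Q$ it is unramified, or transverse, or as in Lemma \ref{lem:star}(2). Then its reduction modulo $2^N$ satisfies $[W(\tau_Q),W(\sigma_Q)]=0$ in $\cW(I)$.
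\end{lemma}
\begin{proof}
Let $\mathfrak F^+$ be the free product of groups $\langle s_\gamma\rangle$, $\gamma\in\Gamma$, of order $2$, and let $\mathfrak F$ be the subgroup of words of even length. This is a free group, and $s_\gamma s_{\gamma'}\mapsto\gamma-\gamma'$ identifies its abelianisation with the augmentation ideal of $\Z[\Gamma]$. Let $s_\gamma$ act on the group ring by the reflection $r\mapsto\gamma-r$. Then $W$ amounts to a lift of $G\to\Gamma$ to the quotient of $\mathfrak F^+\rtimes\Gamma$ by $\mathfrak F^{2^{N+1}}[\mathfrak F,\mathfrak F]$.

The quotient by $\mathfrak F^{2^{N+1}}[\mathfrak F,[\mathfrak F,\mathfrak F]]$ is an extension of this group by $\wedge^2I$. The obstruction to lifting to it vanishes outside $Q$; in the third case this is because the image of $G_v$ is conjugate to a subgroup of $\Gamma$. At $q\in Q$ its invariant is $W(\tau_q)\wedge W(\sigma_q)$.
\end{proof}

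A \emph{frame} is a triple $(L,S,P_0)$, where $P_0$ is a finite set of primes outside $S$, the field $L$ is unramified outside $S\cup P_0$, and for $p\in P_0$ the element $\sigma_p$ acts trivially on $L$ and the inertia group in $\Gamma$ is a $2$-group.

For $n\geq0$, let $\cD_n\subset(\bar I\otimes\bar I)_\Gamma$ be the set of sums $\sum_j\bar m_j\otimes\bar a_j$, where $\bfm$ and $\bfa$ are columns over $I$ of any common length that satisfy
\begin{equation}\label{eq:Dn}
2^n[\bfm,\bfa]=0\text{ in }\cW(I),\qquad2^n\bar\bfa^*\bar\bfm=0\text{ in }\bar R.
\end{equation}
The second equation matters only for $n=0$.

\begin{definition}\label{def:sol}
A \emph{solution of level $n$} for the frame $(L,S,P_0)$ consists of the following.
\begin{enumerate}
\item Disjoint finite sets $P\supset P_0$ and $Q$ of primes outside $S$, with $P\setminus P_0$ and $Q$ split in $L$, and a quadratic character $\psi$ that is trivial on $S\cup Q$, kills $\sigma_p$ for $p\in P$, and is ramified exactly at $P$.
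\item A reflection cocycle $W$ with class in $\cS_{S\cup Q,P}(R^\psi)$, and $\bfm\in I^Q$ with $W(\tau_Q)=2^n\bfm$. For $v\in S$, the restriction $W|_{G_v}$ is the coboundary of an element of $I$.
\item A class $w\in\cS_{S,P}(\bar R)$, trivial on $S$, with $\aug w=\tilde\psi$, and equal to the class of $\bar W$ if $n\geq1$. Both $w$ and $\bar W$ restrict to $\mathbf 1_p$ at every $p\in P_0$ and at one \emph{special prime} $p\in P\setminus P_0$.
\end{enumerate}
We require moreover that
\begin{enumerate}[resume]
\item $\cS_{S,P}(C)\subset\cS_{S,P_0}(C)+wC$ for every $\bar R$-module $C$;
\item the \emph{defect} $\sum_{q\in Q}\bar m_q\otimes w(\sigma_q)$ lies in $\cD_n$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:reflection}
Let $N\geq1$ and $n,\nu\geq0$, and let $c$ be sufficiently large in terms of them. Every frame in which the inertia groups at $P_0$ have order at most $2^\nu$ has a solution of level $n$.
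\end{theorem}

For $n=N$ the cocycle $W$ is unramified at $Q$, so that $Q$ may be discarded. This is the case that we will apply. The proof, by induction on $n$, occupies the rest of the section.

\subsection{Solutions of level $0$}
An \emph{auxiliary field} for $(L,S,P_0)$ is a field $\tilde L\supset L$ such that $(\tilde L,S,P_0)$ is a frame and $\tilde L$ splits all classes in $\cS_{S,P_0}(\bar R)$. It then splits $\cS_{S,P_0}(C)$ for every $\bar R$-module $C$. The smallest auxiliary field is elementary abelian over $L$. Write $\tilde\Gamma=\Gal(\tilde L/k)$. We apply Proposition \ref{prop:link} to $\F_2[\tilde\Gamma]$ and the set $S\cup P_0$, and let $\lambda$ be the type that is $0$ on $S$ and $\mathbf 1_p$ at each $p\in P_0$.

\begin{lemma}\label{lem:lift}
Let $P_2\neq\emptyset$ be a finite set of primes split in $\tilde L$. Let $\tilde u\in H^1(G_{S\cup P_0\cup P_2},\F_2[\tilde\Gamma])$ restrict to $\lambda$, with $\aug\tilde u(\tau_p)=1$ and $\aug\tilde u(\sigma_p)=0$ for $p\in P_2$. Let $u$ be its image in $H^1(k,\bar R)$, and let $\psi=(-1)^{\aug u}$. Then there are a set $Q$ of primes split in $\tilde L(\psi)$ and a cocycle $W$ as in Definition \ref{def:sol}(2), for $n=0$ and $P=P_0\cup P_2$, such that:
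\begin{enumerate}
\item $\bar W$ restricts to $\mathbf 1_p$ for $p\in P_0$, we have $\bar W(\tau_p)=u(\tau_p)$ for $p\in P_2$, and $[W(\tau_Q),W(\sigma_Q)]=0$;
\item for $q\in Q$ there is $u_q\in\cS_{S\cup\{q\},P_0}(\bar R)$, trivial on $S$, with $u_q(\tau_q)=1$; the matrix with columns $u_q(\sigma_Q)$ lifts to an even matrix $U$ over $R$, and $W(\sigma_Q)-UW(\tau_Q)$ reduces to $u(\sigma_Q)$;
\item there is $Q_0\subset Q$ such that the $u_q$, $q\in Q_0$, are trivial on $P_0$ and the entries of $u(\sigma_{Q_0})$ generate $\bar I$.
\end{enumerate}
\end{lemma}
\begin{proof}
We construct $W$ over $\tilde L$ and modulo $2^{N+1}$, and then take its image in $R$. Let $I_j$ be the augmentation ideal of $(\Z/2^j\Z)[\tilde\Gamma]$, twisted by $\psi$. Fix a cocycle $\tilde u$. For $v\in S$ its restriction to $G_v$ is a coboundary. After conjugating $G_v$ by $\tau_p$ for some $p\in P_2$ if necessary, it is the coboundary of an element of $I_1$.

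Take the local lifts of $\tilde\psi$ to be $0$ at $v\in S$. At $p\in P$ take them transverse, with value on $\tau_p$ a lift of $\tilde u(\tau_p)$ of augmentation $1$. Finding a global lift modulo $2^j$ is a problem as in Lemma \ref{lem:PT}, with $M=I_j$, $\cL_v=0$ and $K=\tilde L(\psi)$. The obstructions $o_j$ are compatible as $j$ varies.

Let $\eta\in H^1(K/k,I_{N+1}^\vee)$, and let $z$ generate $\Gal(K/\tilde L)$. The element $z$ is central and acts as $-1$, and $\eta(z)\in2I_{N+2}^\vee$. So in $I_{N+2}^\vee$ we can change $\eta$ by a coboundary to a cocycle $\eta'$ with $\eta'(z)=0$. Such a cocycle factors through $\tilde\Gamma$ and takes values in $I_1^\vee$. Hence $o_{N+1}(\eta)=o_1(\eta')$. Now $\tilde u$ is a global lift modulo $2$ that agrees with the local lifts outside $P_2$, and $\eta'$ is trivial on $P_2$. Thus $o_1(\eta')=0$, and $W$ exists. Lemma \ref{lem:theta} completes the proof of (1).

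The inertia groups above any $p\in P_2$ map under $u$ onto $\bar Ru(\tau_p)$, so they need not fill $\bar R$. They do if $u(\tau_p)=1$ for some $p\in P_2$; \emph{we add this to the hypotheses for part (3)}, and it holds in both of our applications. By the Chebotarev density theorem we can then add to $Q$ a set $Q_0$ of primes, split in $\tilde L(\psi)$, on which all of $H^1(G_{S\cup P_0},\bar R)$ is trivial and for which $u(\sigma_{Q_0})$ generates $\bar I$.

Since $\cS_{S,P_0}(\bar R)$ is trivial on $Q$, Lemma \ref{lem:PT} provides classes $u_q$ as in (2) and (3), and Lemma \ref{lem:spin} provides $U$. Finally, $\bar W-u-\sum u_q\bar W(\tau_q)$ lies in $\cS_{S,P_0}(\bar R)$, and so vanishes on $\sigma_Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reflection} for $n=0$]
Take the smallest auxiliary field. Put $a_0=a(0)$ and $a=a(\lambda)$; after adding a scalar we have $\aug a=0$. Consider the hermitian $\F_2[\tilde\Gamma]$-module with basis $h,h',f$, where $h,h'$ span a hyperbolic plane and $f$ spans the radical. Apply Proposition \ref{prop:link} to the types $0,0,\lambda$ and to the Gram matrix $D$ of the basis
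\[
e_1=h+h'a_0,\qquad e_2=h+h'(a_0+1),\qquad e_3=f+h'+ha.
\]
This gives $P_2=\{p_1,p_2,p_3\}$ and classes $u_1,u_2,u_3$. We have $f=e_1r_1+e_2r_2+e_3$, where $r_1=1+a+a_0a$ and $r_2=1+a_0a$ have augmentation $1$. So $\tilde u=u_1r_1+u_2r_2+u_3$ is transverse at $P_2$, and Lemma \ref{lem:lift} applies. With $w=u$ and the special prime $p_3$ we obtain (1)--(3) of Definition \ref{def:sol}.

A class in $\cS_{S,P}(C)$ has the form $\eta+\sum u_ic_i$ with $\eta\in\cS_{S,P_0}(C)$. As $\eta$ is trivial on $P_2$, the column $(c_i)$ is killed by $D$, so $\sum u_ic_i=wc_3$. This is (4). For (5) take $\bfm=W(\tau_Q)$ and $\bfa=W(\sigma_Q)-U\bfm$. The first equation of \eqref{eq:Dn} holds by Lemmas \ref{lem:even} and \ref{lem:lift}, and the second is \eqref{eq:recip} for $w$ and $\bar W$.
\end{proof}

\subsection{Prescribing the defect}
If we allow $\psi$ to be unramified at some of the transverse primes, then surgery produces any level and any defect.

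\begin{proposition}\label{prop:planned}
Let $\tilde L$ be an auxiliary field for $(L,S,P_0)$, and let $\delta\in\cD_n$. There are a prime $p$ and sets $P^\sharp$ and $Q$ of primes, all split in $\tilde L$, and data $\psi,W,w$ of defect $\delta$ that satisfy (1)--(3) of Definition \ref{def:sol}, with $P=P_0\cup\{p\}\cup P^\sharp$ and special prime $p$, except that $\psi$ is trivial on $P^\sharp$. Moreover, for every $\bar R$-module $C$ we have
\begin{equation}\label{eq:silent}
\cS_{S,P_0\cup P^\sharp}(C)\subset\cS_{S,P_0}(C).
\end{equation}
\end{proposition}
\begin{proof}
By Proposition \ref{prop:link}, there are $p$ and $\tilde u$ of type $\lambda$ with $\tilde u(\tau_p)=1$ and $\aug\tilde u(\sigma_p)=0$. Apply Lemma \ref{lem:lift} with $P_2=\{p\}$, and call the resulting cocycle $W_0$. Put $\bfm_0=W_0(\tau_Q)$ and $\bfa_0=W_0(\sigma_Q)-U\bfm_0$. Then $[\bfm_0,\bfa_0]=0$, and the entries of $\bfa_0$ at $Q_0$ generate $I$.

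Let $(\bfm,\bfa)$ satisfy \eqref{eq:Dn} and represent $\delta$. Write $\bfa=J\bfa_0$, with $J$ supported on the columns $Q_0$, and put $\bfm_1=J^*\bfm$. Then $(\bfm_1,\bfa_0)$ also satisfies \eqref{eq:Dn} and represents $\delta$. By Lemma \ref{lem:even} we have $\bfm_0-2^n\bfm_1=E\bfa_0$ with $E$ even.

Lift $U$ and $E$ to even matrices over $\Lambda[\tilde\Gamma]$. Apply Proposition \ref{prop:surgery} twice, over $\tilde L$ and with $B=Q$: first subtract $U$ times the value on $\tau_Q$ from the value on $\sigma_Q$, and then subtract $E$ times the value on $\sigma_Q$ from the value on $\tau_Q$. Let $P^\sharp$ be the set of all the new primes, and let $x\mapsto x^\sharp$ be the composite. Put $W=W_0^\sharp$. It differs from $W_0$ by terms $u_im_i$ with $m_i\in I$. So it is a reflection cocycle, with the same local behaviour on $S\cup P_0\cup\{p\}$, and
\[
W(\tau_Q)=2^n\bfm_1,\qquad W(\sigma_Q)=\bfa_0.
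\]
We also have $u_q^\sharp(\tau_Q)=u_q(\tau_Q)$ and $u_q^\sharp(\sigma_Q)=0$. Put $w=\bar W-2^n\sum_{q\in Q_0}u_q^\sharp\bar m_{1,q}$. This class is unramified at $Q$, agrees with $\bar W$ on $S\cup P_0$, and satisfies $w(\tau_p)=1$ and $w(\sigma_Q)=\bar\bfa_0$. By \eqref{eq:recip} for $w$ and $\bar W$ we have $w(\sigma_p)^*=2^n\bar\bfa_0^*\bar\bfm_1=0$. So (3) holds, and the defect is $\delta$.

A class in $\cS_{S,P_0\cup P^\sharp}(C)$ has the form $(\eta+\sum u_qc_q)^\sharp$ with $\eta\in\cS_{S,P_0}(C)$. Here $\eta$ is trivial on $Q$, so $\eta^\sharp=\eta$. The value of the class on $\tau_q$ is therefore $c_q$, which must be $0$. This proves \eqref{eq:silent}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:reflection}}
Assume the theorem for $n$, and for all $N$ and $\nu$. It suffices to construct data of level $n+1$ satisfying (1)--(4) of Definition \ref{def:sol}. Indeed, if we do so modulo $2^{N+1}$ and reduce, then (5) follows from Lemma \ref{lem:theta}, with $\bfa=W(\sigma_Q)$.

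A solution for a larger $S$ is also one for the given $S$. So we may assume that no non-zero class in $\cS_{S,P_0}(\bar R)$ is trivial on $S$. Next apply Proposition \ref{prop:link} to $\bar R$, the types $0,0$, and the invertible matrix $\left(\begin{smallmatrix}s&s+1\\s+1&s\end{smallmatrix}\right)$, where $s=a(0)+a(0)^*$. This gives primes $p_*,p_*'$ split in $L$. As in the proof of Proposition \ref{prop:surgery}, the set $P_1=P_0\cup\{p_*,p_*'\}$ satisfies $\cS_{S,P_1}(C)=\cS_{S,P_0}(C)$ for all $C$. Let $\tilde L$ be the smallest auxiliary field for $(L,S,P_1)$.

\smallskip\noindent\textbf{Step 1: the candidates.}
Write $\cD_n=\{\delta_1,\dots,\delta_t\}$. For $i=1,\dots,t$ in turn, apply Proposition \ref{prop:planned} to $\delta_i$ and to the frame $(L,S_i,P_1)$, where $S_i$ consists of $S$ and the primes obtained at the earlier stages. Use the smallest auxiliary field that splits the earlier reflection cocycles; its inertia groups at $P_1$ are bounded independently of $i$. We obtain $p_i,P_i^\sharp,Q_i,\psi_i,W_i,w_i$. For $i\neq j$, the data $\psi_i,W_i,w_i$ are trivial on $\{p_j\}\cup P_j^\sharp\cup Q_j$. Put $P^\sharp=\bigcup_iP_i^\sharp$. Applying \eqref{eq:silent} for $i=t,\dots,1$ gives
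\begin{equation}\label{eq:allsilent}
\cS_{S,P_1\cup P^\sharp}(C)\subset\cS_{S,P_0}(C).
\end{equation}

\smallskip\noindent\textbf{Step 2: one twist for all candidates.}
Let $L'$ be the smallest extension of $\tilde L$ that splits all $W_i$ and $w_i$. Put
\[
P_0'=P^\sharp\cup\{p_*\},\qquad S'=S\cup(P_1\setminus\{p_*\})\cup\bigcup_i(\{p_i\}\cup Q_i).
\]
Then $(L',S',P_0')$ is a frame, with inertia groups at $P_0'$ of order at most $2^N$. By induction it has a solution $P',Q',\psi',W',w'$ of level $n$. Let $\pi$ be the projection from the group ring of $\Gal(L'/k)$ to $R$. It sends the defect of this solution into $\cD_n$. \emph{Fix the index $i$ for which the image is $\delta_i$.}

Apply Lemma \ref{lem:star}(3) to $W_i$, $W'$ and $p_*$, obtaining $m\equiv1$ modulo $2$. Put
\[
\psi=\psi_i\psi',\quad V=W_i*_mW',\quad w=w_i+\pi w',\quad P=(P_1\cup\{p_i\}\cup P')\setminus\{p_*\},\quad Q=Q_i\cup Q'.
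\]
On $S'$ the data $\psi,V,w$ agree locally with $\psi_i,W_i,w_i$. They are trivial at $p_*$. At the other primes of $P'$, the character $\psi$ is ramified and $V,w$ are transverse. Thus (1)--(3) of Definition \ref{def:sol} hold for $(L,S,P_0)$ at level $n$, with special prime $p_i$. The map $\xi$ of Lemma \ref{lem:star} is congruent to $\pi$ modulo $2$. So we have $V(\tau_Q)=2^n\bfm$ with
\begin{equation}\label{eq:cancel}
\sum_{q\in Q}\bar m_q\otimes w(\sigma_q)=\delta_i+\delta_i=0.
\end{equation}

\smallskip\noindent\textbf{Step 3: property (4).}
Let $\eta\in\cS_{S,P}(C)$. After subtracting an element of $wC$, we may assume that it is unramified at $p_i$. By \eqref{eq:recip} for $\pi w'$ and $\eta$, it is transverse at $p_*$, and so lies in $\cS_{S',P'}(C)$. Hence $\eta=\eta_1+w'a$ with $\eta_1\in\cS_{S',P_0'}(C)$ and $a\in C$. Since $\eta_1$ agrees with $\eta$ on $S'$, it lies in $\cS_{S,P_1\cup P^\sharp}(C)$, and thus in $\cS_{S,P_0}(C)$ by \eqref{eq:allsilent}. Evaluating at $\tau_{p_*}$ gives $a=0$.

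\smallskip\noindent\textbf{Step 4: raising the level.}
Let $K=L(\psi)$. We claim that there is a cocycle $y$ in $I^\psi$ that is trivial on $S\cup\{p_i\}$, transverse at $P$, satisfies $y(\tau_Q)=\bfm$, and is otherwise ramified only at primes $q$ split in $K$, with $y(\tau_q)\in2I$. By Lemma \ref{lem:PT} and the Chebotarev density theorem, it is enough to show that
\begin{equation}\label{eq:needed}
\sum_{q\in Q}\langle m_q,\eta(\sigma_q)\rangle=0
\end{equation}
for every $\eta\in H^1(G_{S\cup P},(I^\psi)^\vee)$ that is transverse at $P\setminus\{p_i\}$ and satisfies $2\eta|_{G_K}=0$.

The restriction to $G_L$ of $\eta-\tilde\psi\,\eta(\tau_{p_i})$ vanishes on $\tau_{p_i}$ and agrees with $\eta$ on $G_K$. It is therefore a homomorphism to $I^\vee[2]$. Its coordinates define classes in $H^1(G_{S\cup P},\bar R)$ that are transverse at $P\setminus\{p_i\}$, and so also at $p_i$, by \eqref{eq:recip} with $w$. By Step 3 they factor through the field cut out by $w$ over $\tilde L$.

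Now $w$ maps $G_{\tilde L(\psi)}$ onto $\bar I$, as one sees on commutators with $\tau_{p_i}$. On that group we therefore have $\eta=f\circ w$ for an equivariant map $f\colon\bar I\to I^\vee[2]$. All primes of $Q$ split in $\tilde L(\psi)$, so \eqref{eq:needed} follows from \eqref{eq:cancel}.

Put $W=V-2^ny$. This satisfies (2) at level $n+1$, for a new set $Q$. If $n\geq1$, then $\bar W=\bar V$ has class $w$. If $n=0$, then $\bar W-w$ lies in $\cS_{S,P}(\bar R)$ and is unramified at $p_i$, so it lies in $\cS_{S,P_0}(\bar R)$. It is trivial on $S$, and hence zero. So (3) holds, and the proof is complete.\qed

\section{The Brauer--Manin obstruction}\label{sec:BM}
In this section we turn Condition \ref{cond:BM} into the hypothesis of Lemma \ref{lem:even}.

\subsection{The family of twists}
Let $T$ be the $2$-adic Tate module of $A$. Fix a cocycle representing $\zeta$, and let $k_\infty$ be the smallest field splitting $T$ and $\zeta$. The group $\Delta=\Gal(k_\infty/k)\times\{\pm1\}$ is topologically finitely generated. It acts on $T$, the central element $z=(1,-1)$ acting as $-1$, and it acts on $\mu$ through the first factor. So $H^i(\Delta,T^\vee)$ is killed by $2$, and is finite for $i=1$. Define
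\[
\cG=\{(a,g)\in T\rtimes\Delta:a\equiv\zeta(g)\bmod2\}.
\]
This is an extension of $\Delta$ by $2T$, which we identify with $T$.

For a profinite group $\Pi\to\Delta$, let $\cG_\Pi$ be the pullback of $\cG$. Let $\cH(\Pi)$ be the second cohomology group of the complex $C^\bullet(\cG_\Pi,\mu)/C^\bullet(\Pi,\mu)$. There are exact sequences
\begin{gather}
H^2(\Pi,\mu)\to H^2(\cG_\Pi,\mu)\to\cH(\Pi)\to H^3(\Pi,\mu)\to H^3(\cG_\Pi,\mu),\label{eq:seq1}\\
0\to H^1(\Pi,T^\vee)\to\cH(\Pi)\to\Hom(\wedge^2T,\mu)^\Pi\to H^2(\Pi,T^\vee).\label{eq:seq2}
\end{gather}

Let $\cY=(Y_1\times\Gm)/\mu_2\to\Gm$ be the family with fibre $Y_d$ over $d$. Away from the fixed points, $\cY$ is a $\Gm$-torsor over an open subset of $X$. So its unramified Brauer group is $\Br(X)$. Put $\Pi_0=\pi_1(\mathbb G_{m,k})$. The coverings induced by multiplication by powers of $2$ give a map $\pi_1(\cY)\to\cG_{\Pi_0}$. Comparing the Leray and Hochschild--Serre spectral sequences, we obtain $H^2(\cG_{\Pi_0},\mu)=H^2(\cY,\mu)$, and similarly for each fibre. A point of $Y_d(k_v)$ gives a homomorphism $G_v\to\cG$, whose first coordinate is the Kummer class of the image of the point in $A_d(k_v)$.

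\begin{proof}[Proof of the ``if'' part of Theorem \ref{thm:descent}]
The group $\Br(X)$ is finite modulo constants \cite[\S2]{SZ}. Pull back a set of representatives of its $2$-primary part to $\cY$, and lift them to $H^2(\cG_{\Pi_0},\mu)$. For some $n$, all the lifts are inflated from $\cG_{\Pi_0}/2^nT$. If the class of $Y_d$ lies in $2^n\Sha(A_d/k)$, then $Y_d$ has an everywhere locally soluble $2^n$-covering $Y'$. The map $\pi_1(Y')\to\cG_{\Pi_0}/2^nT$ factors through $G$, so our classes become constant on $Y'$. The image in $X$ of a general adelic point of $Y'$ is as required.
\end{proof}

\subsection{Choosing a fibre}
From now on we assume Condition \ref{cond:BM}. For $\Pi=G$ or $G_S$, the group $H^3(\Pi,\mu)$ is the product of the groups $H^3(k_v,\mu)$ over the real places. The same holds for $\Pi_0$, because $H^2(k,\Q_2/\Z_2)=0$. So real points make the last map of \eqref{eq:seq1} injective, and $\cH(\Pi_0)=H^2(\cY,\mu)/H^2(\Gm,\mu)$. The analogous statement holds for each locally soluble fibre.

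\begin{lemma}\label{lem:fibre}
There are $d\in\cF^b$ and a point of $Y_d(\bA_k)$ that is orthogonal to the image of $\cH(\Delta)$. We can take $d$ to have valuation $1$ at an arbitrarily large prime.
\end{lemma}
\begin{proof}
We first show that $\cH(\Delta)$ has finite image in $\Br(\cY)/\Br(\Gm)$. By \eqref{eq:seq2}, its maximal divisible subgroup has finite index. By the Tate conjecture for divisors on $A$ \cite{Faltings}, the group $\Pic(\cY)\otimes\Q_2/\Z_2$ maps onto the divisible part of $\Hom(\wedge^2T,\mu)^G$. Moreover $H^1(\Pi_0,T^\vee)$ is killed by $2$, since the geometric monodromy acts as $-1$. So the divisible part of $\cH(\Delta)$ maps into the image of $\Pic(\cY)\otimes\Q_2/\Z_2$, which dies in $\Br(\cY)$.

Let $\mathcal B_1\subset\Br(\cY)[2^\infty]$ be a finite group mapping onto this finite image. Let $F/k$ be a finite Galois extension over which a fixed point of the involution defines a section of $\cY\to\Gm$ on which $\mathcal B_1$ vanishes. Let $\mathcal B$ be generated by $\mathcal B_1$ and the cyclic algebras $(t,\theta)$, where $t$ is the coordinate on $\Gm$ and $\theta$ is a character of $\Gal(F/k)$. The non-zero elements of $\mathcal B$ of odd order are ramified. So Condition \ref{cond:BM} gives local points of $\cY$, lying over $b$ at $\Sigma$, that are orthogonal to the unramified part of $\mathcal B$. Harari's formal lemma \cite[Corollaire 2.6.1]{Harari} allows us to change them outside $\Sigma$ into an adelic point $(y_v)$ of $\cY$ that is orthogonal to all of $\mathcal B$.

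Let $(d_v)$ be the id\`ele below $(y_v)$. By class field theory it equals $d_0N_{F/k}(\alpha)$, with $d_0\in k^\times$ and $\alpha$ an id\`ele of $F$. Choose $S\supset\Sigma$ outside which $\cY$ and $\mathcal B$ have good reduction and $(y_v)$ is integral. By Dirichlet's theorem there is $\beta\in F^\times$ such that $\beta/\alpha$ is close to $1$ at the finite places above $S$, is positive at the real places, and is a unit elsewhere, except that it has valuation $1$ at one large prime of degree $1$. Let $p$ be the prime below that one, and put $d=d_0N_{F/k}(\beta)$.

For $v\in S$, the set $Y_d(k_v)$ contains a point at which $\mathcal B_1$ takes the same values as at $y_v$. At $p$, which splits in $F$, the section gives a point at which $\mathcal B_1$ vanishes. At the remaining places $Y_d$ has an integral point by Lang's theorem, and $\mathcal B_1$ vanishes there too.
\end{proof}

\subsection{Lifting $\zeta$}
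Fix $d$ as in Lemma \ref{lem:fibre}, and let $G$ act on $T$ as on the Tate module of $A_d$. The resulting map $G\to\Delta$ is surjective. Its kernel is $G_{K_\infty}$, where $K_\infty=k_\infty(\sqrt d)$.

\begin{proposition}\label{prop:lift}
There are a set $S\supset\Sigma$ outside which $K_\infty/k$ is unramified, elements $g_1,\dots,g_s$ of $G_{K_\infty}$, and $\bfm,\bfa\in T^s$ with the following properties.
\begin{enumerate}
\item A class in $H^1(G_S,T^\vee)$ that vanishes on all $g_j$ vanishes on $G_{K_\infty}$.
\item The entries of $\bfa$ generate $T$, and $[\bfm,\bfa]=0$ in $\cW(T)$.
\item For every $N$ there is a set $B=\{q_1,\dots,q_s\}$ of primes, with $\sigma_{q_j}$ arbitrarily close to $g_j$ in $G_S$, and a lift $x\in H^1(G_{S\cup B},T/2^N)$ of $\zeta$ that satisfies the Selmer conditions for $A_d$ at $S$, such that $x(\tau_B)=2\bfm$ and $x(\sigma_B)=2\bfa$.
\end{enumerate}
\end{proposition}
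\begin{proof}
The adelic point of Lemma \ref{lem:fibre} gives local sections $\rho_v\colon G_v\to\cG_G$. The functional $\BM(\beta)=\sum_v\inv_v\rho_v^*\beta$ on $\cH(G)$ kills the image of $\cH(\Delta)$.

We first show that $\cH(G)$ maps onto $\Phi=\Hom(\wedge^2T,\mu)^G$. The group $H^2(k,T^\vee)=H^2(k,A_d^\vee)[2^\infty]$ injects into the product of its analogues at the real places \cite[I.6.26]{Milne}. At a real place we have $\cG_{G_v}=T\rtimes G_v$, and $T$ has a basis that $G_v$ permutes up to sign. The nilpotent group from the proof of Lemma \ref{lem:spin} then extends each $\phi\in\Phi$ to $T\rtimes G_v$. So the last map of \eqref{eq:seq2} is zero. As $2\Phi$ has finite index in $\Phi$ and comes from $\cH(\Delta)$, we can choose $S$ such that $\cH(G_S)$ maps onto $\Phi$.

Over $G_{K_\infty}$ the extension $\cG_G$ is a direct product. So the commutator pairing of $\beta\in\cH(G_S)$ defines a homomorphism $\ell_\beta\colon G_{K_\infty}\to T^\vee$. By inflation--restriction for the complex $\tau_{\geq1}R\Gamma(T,\mu)$, we have $\ell_\beta=0$ only if $\beta$ comes from $\cH(\Delta)$. Since $\cH(G_S)$ is cofinitely generated, there are finitely many $g_j\in G_{K_\infty}$ and $m_j\in T$ such that (1) holds and
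\begin{equation}\label{eq:BMzero}
\BM(\beta)+\sum_j\langle m_j,\ell_\beta(g_j)\rangle=0\quad\text{for all }\beta\in\cH(G_S).
\end{equation}
We include pairs with $g_j=1$ and with $m_j$ running through a basis of $T$.

Given $N$, lift each $\phi\in\Phi[2^N]$ to a class $\beta_\phi\in H^2(\cG_{G_S},\mu)$. Choose $N'\geq N$ such that all $\beta_\phi$ are inflated from $\cG_{G_S}/2^{N'}T$. Let $\kappa$ be a cocycle defining this extension, and let $t$ be its first coordinate, with signs chosen so that $dt=\kappa$. The image of $\eta\in H^1(G_S,(T/2^{N'})^\vee)$ under \eqref{eq:seq2} is represented by $t\cup\eta$. Hence $\BM(\eta)$ is the functional $o(\eta)$ of Lemma \ref{lem:PT}, for $t_v=\rho_v^*t$.

Take primes $q_j$ with $\sigma_{q_j}$ sufficiently close to $g_j$. By \eqref{eq:BMzero} and Lemma \ref{lem:PT}, there is a lift $\rho\colon G\to\cG_{G_S}/2^{N'}T$ that is conjugate to $\rho_v$ for $v\in S$, has $\rho(\tau_{q_j})=m_j$, and is otherwise unramified. Let $x$ be the cocycle obtained from it through $\cG\subset T\rtimes\Delta$, and write $x(\sigma_{q_j})=2a_j$. The invariant of $\rho^*\beta_\phi$ at $q_j$ is a commutator, namely $\langle m_j,\ell_{\beta_\phi}(g_j)\rangle+\phi(m_j\wedge a_j)$. Reciprocity and \eqref{eq:BMzero} therefore give $\sum_j\phi(m_j\wedge a_j)=0$. Thus $[\bfm,\bfa]=0$ in $\cW(T)/2^N$.

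For each of the indices $j$ that we added, adjoin one more prime, whose Frobenius element is close to $\tau_{q_j}$. It contributes an index with $g=1$, $m=0$ and $a=m_j$, so that the entries of $\bfa$ now generate $T$. Finally, let $N$ and the quality of the approximations tend to infinity, and pass to a subsequence along which $\bfa$ converges.
\end{proof}

\section{Hasse principle for Kummer varieties}\label{sec:kummer}
We now prove Theorem \ref{thm:main} and the remaining part of Theorem \ref{thm:descent}. Keep the notation of Proposition \ref{prop:lift}, and replace $A$ by $A_d$. We denote a lift of $z$ to $G$ by $z$ also. We will twist $A$ by a character that is trivial on $S$, and so will stay in the family $\cF^b$. Extend $\bfm$ and $\bfa$ by a zeroth entry equal to $0$. By Lemma \ref{lem:even}, there is an even matrix $E$ of size $s+1$ with $E\bfa=\bfm$. For Theorem \ref{thm:descent} any such $E$ will do. For Theorem \ref{thm:main} we choose it as follows.

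\subsection{Choice of the matrix}\label{sec:matrix}
Assume the hypotheses of Theorem \ref{thm:main}. Let $V=T\otimes\Q$, with the alternating form $e$ of a polarisation. Give $V^s\oplus V^s$ the symmetric form $e(\bfm',\bfa'')-e(\bfa',\bfm'')$. We say that a class in $H^1(k,T/2^N)$ \emph{realises} a vector in $T^s\oplus T^s$ if it satisfies the Selmer conditions outside $B$ and takes that value on $(\tau_B,\sigma_B)$.

By Proposition \ref{prop:lift}(1), evaluation at the $g_j$ has finite kernel on $\Sel_{2^\infty}(A^\vee/k)$. So the annihilator of its image in $T^s$ has corank $\rk_2(A/k)$. By Lemma \ref{lem:PT}, each vector in a basis of this annihilator is, for every $N$, the first half of a realised vector. Pass to a subsequence of the sets $B$ along which the second halves converge. Let $\cL$ be the span of the limits and of the vectors $(0,(\eta(g_j))_j)$ for $\eta\in\varprojlim\Sel_{2^n}(A/k)$. All elements of $\cL$ are realised for every $N$, with suitable $B$.

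The space $\cL\otimes\Q$ has dimension $s\dim V$, and by reciprocity it is orthogonal to every limit of realised vectors. It is therefore Lagrangian, is stable under $\End A$, and contains $(\bfm,\bfa)$. Its intersection with $0\oplus V^s$ is $\Q\otimes\varprojlim\Sel_{2^n}(A/k)$. Let $\cL^+\subset T^{s+1}\oplus T^{s+1}$ be the sum of $2\cL$ and of $0\oplus2T$, the latter placed in the zeroth coordinate. Put $r=\rk\End A$.

\begin{lemma}\label{lem:generic}
There is an even $E$ with $E\bfa=\bfm$ such that $\mathcal N=\{\bfm'-E\bfa':(\bfm',\bfa')\in\cL^+\}$ has corank $r$ in $T^{s+1}$.
\end{lemma}
\begin{proof}
The Rosati involution is trivial. So $V$ is an orthogonal sum of symplectic spaces $V_i$ over the fields $F_i$, and $\cL^+\otimes\Q$ is a sum of Lagrangians $\cL_i$ in the split quadratic spaces $V_i^{s+1}\oplus V_i^{s+1}$. By Condition \ref{cond:odd}, and since $\dim V_i$ is even, $\cL_i$ meets $0\oplus V_i^{s+1}$ in odd dimension. The graph $\{(E_i\bfa',\bfa')\}$ of a self-adjoint $E_i$ is a Lagrangian in the same family as $0\oplus V_i^{s+1}$, so it too meets $\cL_i$ in odd dimension.

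Consider the Lagrangians of this family that contain the $i$-th component $\mathbf v\neq0$ of $(\bfm,\bfa)$. They form one of the two families of Lagrangians in $\mathbf v^\perp/\mathbf v$. By parity, a general member meets $\cL_i$ only in $F_i\mathbf v$. So the same is true of the graph of $E_i$, for $E_i$ in a dense Zariski open subset of the affine space of self-adjoint maps whose graph contains $\mathbf v$.

By \cite{Faltings}, the $\Z_2$-algebra generated by $G$ is an order in $\prod_i\End_{F_i}V_i$. Hence the even $E$ with $E\bfa=\bfm$ form a non-empty $2$-adically open subset of the product of these affine spaces. For a general such $E$, the graph meets $\cL^+\otimes\Q$ in dimension $\sum_i[F_i:\Q_2]=r$. This dimension is the corank of $\mathcal N$.
\end{proof}

Let $2^h$ kill the torsion of $T^{s+1}/\mathcal N$. The integer $h$ does not depend on $N$.

\subsection{Construction of the twist}
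Fix $N$, and let $c$ be large enough for Theorem \ref{thm:reflection} with $n=\nu=N$. Let $L_0\subset K_\infty$ be a finite Galois extension of $k$ that contains $\mu_{2^c}$ and splits $T/2^{N+1}$ and $\zeta$. Let $R_0$ be its group ring over $\Lambda$, with augmentation ideal $I_0$, and put $M=T/2^N$. Choose $B$ and $x$ as in Proposition \ref{prop:lift}. We take the approximation so close that $B$ splits in $L_0$ and that all classes in $H^1(G_S,M^\vee)$ take the same values on $\sigma_{q_j}$ and $g_j$. Those that are trivial on $B$ then factor through $\Delta$, and so are killed by $2$.

We twist twice. The first twist only serves to provide a prime to which Lemma \ref{lem:star}(3) applies.

\smallskip\noindent\textbf{The first twist.}
Choose a finite set $Q_0$ of new primes, split in $L_0$, such that no non-zero class in $H^1(G_S,\bar R_0)$ is trivial on $Q_0$. Let $L$ be the smallest extension of $L_0$ that splits $H^1(G_{S\cup B\cup Q_0},M)$. Let $P_1,\psi_1,W_1$ be a solution of level $N$ for the frame $(L,S\cup B\cup Q_0,\emptyset)$, with special prime $p_0$.

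The values of $W_1$ on commutators with $\tau_{p_0}$ show that $W_1(G_{L(\psi_1)})=I$. So there is a prime $q_0$, split in $L(\psi_1)$, with $W_1(\sigma_{q_0})=1-z$. Put $B^+=B\cup\{q_0\}$ and $K_1=L_0(\psi_1)$.

The class $x$, and any class that is divisible by $2$, has a representative $y$ with $y(z)=0$. Then $y*_0W_1$ has the same local classes as $y$ on $S\cup B\cup Q_0$, and is trivial at $q_0$. Also, for $m\in M$ the cocycle $W_1m$ is trivial on $S\cup B\cup Q_0$ and takes the value $2m$ on $\sigma_{q_0}$. Thus $(2\bfm,2\bfa)$, and in the setting of Section \ref{sec:matrix} every vector of $\cL^+$, is the value at $B^+$ of a class in $\cS_{S\cup B^+,P_1}(M^{\psi_1})$ that satisfies the Selmer conditions at $S$. The first of these classes lifts $\zeta$.

\begin{lemma}\label{lem:strict1}
If $\eta\in\cS_{S,P_1}((M^\vee)^{\psi_1})$ is trivial on $B^+$, then $4\eta$ vanishes on $G_{K_1}$.
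\end{lemma}
\begin{proof}
Let $q\in Q_0$ and $m\in M$. Lemma \ref{lem:PT} gives $y\in H^1(G_{S\cup B\cup\{q\}},M)$, trivial on $S$, with $y(\tau_q)=2m$. Reciprocity for $y*_0W_1$ and $\eta$ shows that $2\eta$ is trivial on $Q_0$.

Let $W_0$ be the image of $W_1$ in $R_0$. The field cut out by $2\eta$ and $W_0$ has Galois group $H\rtimes\langle\tau_{p_0}\rangle$ over $L_0$, where $H$ is a $\Lambda$-module on which $\tau_{p_0}$ acts as $-1$. The quadratic characters of this group lie in $\cS_{S,P_1}(\bar R_0)$ and are trivial on $Q_0$. By Definition \ref{def:sol}(4) and the choice of $Q_0$, they lie in $\bar W_0\bar R_0$. Hence $H$ is generated by $[L_0:k]-1$ elements. It maps onto $I_0$, which is free of that rank over $\Lambda$, so $H\cong I_0$.

On $G_{K_1}$ we therefore have $2\eta=f\circ W_0$, with $f\colon I_0\to M^\vee$ linear over $R_0$. Triviality at $q_0$ gives $f(1-z)=0$. As $z$ is central in $R_0$, we obtain $2f(a)=(1-z)f(a)=af(1-z)=0$ for all $a\in I_0$.
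\end{proof}

\noindent\textbf{The second twist.}
Choose a finite set $Q_1$ of new primes, split in $K_1$, such that $\psi_1$ is the only non-trivial character in $\cS_{S,P_1}(\bar R_0)$ that is trivial on $Q_1$. Put $S_1=S\cup B^+\cup Q_1$. Lift $E$ to an even matrix over $R_0$. Apply Proposition \ref{prop:surgery} to $L_0$, $\psi_1$, the set $S_1\cup P_1$, and the map $(\bfm',\bfa')\mapsto(\bfm'-E\bfa',\bfa')$ at $B^+$. Let $P^\sharp$ be the resulting set of primes.

Let $L'$ be the smallest extension of $K_1$ that splits $y^\sharp$ for all $y\in\cS_{S_1,P_1}(M^{\psi_1})$. Let $P_2,\psi_2,W_2$ be a solution of level $N$ for the frame
\[
\big(L',\ S_1\cup(P_1\setminus\{p_0\}),\ P^\sharp\cup\{p_0\}\big).
\]
Put $\psi=\psi_1\psi_2$ and $P=(P_1\cup P_2)\setminus\{p_0\}$, and let $A'$ be the twist of $A$ by $\psi$. The character $\psi$ is trivial on $S_1$ and ramified exactly at $P$. For each $y$ as above, Lemma \ref{lem:star}(3) at $p_0$ gives a class
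\[
y'=y^\sharp*_mW_2\in\cS_{S_1,P}(M^\psi).
\]
It agrees with $y$ on $S\cup Q_1$, and satisfies
\begin{equation}\label{eq:moved}
y'(\tau_{B^+})=y(\tau_{B^+})-Ey(\sigma_{B^+}).
\end{equation}

At $p\in P$, the Selmer condition for $A'[2^N]$ is the transverse condition. Indeed, a cocycle $t$ from $G_p$ to $T^\psi$ satisfies $-2t(\sigma_p)=(\sigma_p-1)t(\tau_p)\in2^{N+1}T$. This gives one inclusion, and both groups have order $\#A[2]$. The same applies to the dual of $A'$.

\begin{proof}[Proof of the ``only if'' part of Theorem \ref{thm:descent}]
Take $y=x*_0W_1$. By \eqref{eq:moved}, the class $y'$ is unramified at $B^+$, so it lies in $\Sel_{2^N}(A'/k)$. The values of $y$ at $B^+$ and on $\tau_{p_0}$ are divisible by $2$, so $y'\equiv y^\sharp\equiv y\equiv\zeta$ modulo $2$. Hence the $2$-covering of $A'$ defined by $\zeta$ has its class in $2^{N-1}\Sha(A'/k)$.
\end{proof}

\subsection{Bounding the Selmer group}
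\begin{lemma}\label{lem:strict2}
If $\eta\in\cS_{S,P}((M^\vee)^\psi)$ is trivial on $B^+$, then $8\eta=0$.
\end{lemma}
\begin{proof}
Let $q\in Q_1$ and $m\in M$. Lemmas \ref{lem:PT} and \ref{lem:strict1} give $y\in\cS_{S\cup B^+\cup\{q\},P_1}(M^{\psi_1})$, trivial on $S$, with $y(\tau_q)=4m$. Reciprocity for $y'$ and $\eta$ shows that $4\eta$ is trivial on $Q_1$.

Next let $\theta\in\cS_{S,P}(\bar R_0)$ be trivial on $B^+\cup Q_1$. By \eqref{eq:recip} with the image of $\bar W_2$ in $\bar R_0$, it is transverse at $p_0$. By Definition \ref{def:sol}(4) and Proposition \ref{prop:surgery}, we have $\theta=\theta_1^\sharp+\bar W_2a$, where $\theta_1\in\cS_{S,P_1}(\bar R_0)$ is trivial on $B^+\cup Q_1$. There are only two such $\theta_1$, and $a=\theta_1(\tau_{p_0})$. So $\theta$ is trivial or equal to $\psi$.

The field cut out by $4\eta$ has Galois group $H\rtimes\{\pm1\}$ over $L_0$, where $H=4\eta(G_{L_0(\psi)})$. We have just shown that this group has only one non-trivial quadratic character, so $H=0$. Thus $4\eta$ is inflated from $\Gal(L_0(\psi)/k)$, which has a central element acting as $-1$. It is therefore killed by $2$.
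\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $E$ as in Lemma \ref{lem:generic}, and $N\geq h+5$. By Lemma \ref{lem:strict2}, evaluation at $\sigma_{B^+}$ on $\Sel_{2^N}(A'^\vee/k)$ has kernel killed by $8$. By reciprocity and \eqref{eq:moved}, its image annihilates $\mathcal N$. So $2^{h+3}\Sel_{2^N}(A'^\vee/k)$ is generated by $r$ elements, and the same holds for its quotient $2^{h+3}\big(\Sel_{2^\infty}(A'^\vee/k)[2^N]\big)$.

By Condition \ref{cond:odd}, the group $\Sel_{2^\infty}(A'^\vee/k)$ has corank at least $r$. It follows that the corank is exactly $r$, and that the quotient by the maximal divisible subgroup is killed by $2^{h+3}$. By the Cassels--Tate pairing, the quotient of $\Sha(A'/k)[2^\infty]$ by its maximal divisible subgroup is also killed by $2^{h+3}$. The class of our $2$-covering lies in $2^{N-1}\Sha(A'/k)$, so it vanishes in that quotient.

We obtain infinitely many twists by varying the large prime in Lemma \ref{lem:fibre}, which belongs to $S$.
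\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:points}]
For $d$ as in Theorem \ref{thm:main}, finiteness implies that $Y_d\cong A_d$ and that every simple factor of $A_d$ has positive rank. These factors are pairwise non-isogenous, so $A_d(k)$ is Zariski dense in $A_d$.
\end{proof}

\section{Hasse principle for Kummer surfaces of product type}\label{sec:product}
\begin{proof}[Proof of Corollary \ref{cor:product}]
The surface $X$ is attached to $A=E_1\times E_2$, for which $\End A=\Z^2$. Here $Y_d$ is the product of the curves $C_{i,d}\colon dy^2=f_i(x)$. The root number of $E_{i,d}$ is $\prod_{v\in\Sigma}w_v(E_{i,d})(-1,d)_v$, where $w_v$ is the local root number, and so it depends only on $b$. By a theorem of Monsky \cite{Monsky} it equals $(-1)^{\rk_2(E_{i,d}/\Q)}$. Thus (1) is a special case of Corollary \ref{cor:points}.

For (2), we claim that each element of $\Br(X)[2^\infty]$ is constant on $X(\Q_p)$ for $p=p_1$. As $f_2$ has no root modulo $p$, the set $Y_d(\Q_p)$ is empty when $d$ has odd valuation. When $d$ is a unit, $C_{2,d}$ has good reduction, and $C_{1,d}$ has a regular model whose special fibre is geometrically integral with one node. So both curves have $\Q_p$-points, and all of these reduce to smooth points.

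Applying the Kummer construction to the product of the smooth loci, we obtain a smooth model $\mathcal X/\Z_p$ of $X$ with $\mathcal X(\Z_p)=X(\Q_p)$. Its geometric special fibre is the Kummer surface of the product of $\Gm$ and an elliptic curve. This has no connected \'etale double cover, because $\Z_2^3\rtimes\{\pm1\}$ is generated by reflections. Hence the residue of a $2$-primary Brauer class along the special fibre is constant. After subtracting a constant class, the class extends to $\mathcal X$, and the claim follows.

By symmetry the claim holds at $p_2$ also. We may therefore take $b_{p_1}$ and $b_{p_2}$ to be arbitrary unit classes without affecting Condition \ref{cond:BM}. Changing $b_{p_i}$ interchanges split and non-split multiplicative reduction for $E_i$. It thus changes the root number of $E_{i,d}$, and preserves that of the other curve. So (2) reduces to (1).
\end{proof}

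\begin{thebibliography}{KLR05}
\bibitem[BM25]{BM25} A. Bartel and A. Morgan, \emph{Hasse principle in twist families and distributions of $2$-Selmer groups}, arXiv:2508.14026.
\bibitem[BM26]{BM26} A. Bartel and A. Morgan, \emph{On $2$-Selmer distributions for abelian varieties with extra endomorphisms}, with an appendix by S. Frengley, arXiv:2612.02246.
\bibitem[CTS26]{CTS26} J.-L. Colliot-Th\'el\`ene and A. N. Skorobogatov, \emph{Hasse principles from BSD for small Selmer corank}, arXiv:2612.02859.
\bibitem[Dem26]{Demeio} J. L. Demeio, \emph{Solvable descent and the Grunwald problem for solvable groups}, arXiv:2604.18099.
\bibitem[Fal83]{Faltings} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).
\bibitem[Har94]{Harari} D. Harari, \emph{M\'ethode des fibrations et obstruction de Manin}, Duke Math. J. 75 (1994).
\bibitem[Har19]{Harpaz} Y. Harpaz, \emph{Second descent and rational points on Kummer varieties}, Proc. Lond. Math. Soc. 118 (2019).
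\bibitem[HS16]{HS} Y. Harpaz and A. N. Skorobogatov, \emph{Hasse principle for Kummer varieties}, Algebra Number Theory 10 (2016).
\bibitem[KLR05]{KLR} C. Khare, M. Larsen and R. Ramakrishna, \emph{Constructing semisimple $p$-adic Galois representations with prescribed properties}, Amer. J. Math. 127 (2005).
\bibitem[MR04]{MR} B. Mazur and K. Rubin, \emph{Kolyvagin systems}, Mem. Amer. Math. Soc. 168 (2004).
\bibitem[Mil06]{Milne} J. S. Milne, \emph{Arithmetic duality theorems}, second edition, 2006.
\bibitem[Mon96]{Monsky} P. Monsky, \emph{Generalizing the Birch--Stephens theorem. I}, Math. Z. 221 (1996).
\bibitem[Mor19]{Mor19} A. Morgan, \emph{Quadratic twists of abelian varieties and disparity in Selmer ranks}, Algebra Number Theory 13 (2019).
\bibitem[Mor25]{Mor25} A. Morgan, \emph{Hasse principle for Kummer varieties in the case of generic $2$-torsion}, Proc. Lond. Math. Soc. (2025).
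\bibitem[MS24]{MS} A. Morgan and A. N. Skorobogatov, \emph{Hasse principle for intersections of two quadrics via Kummer surfaces}, preprint, 2024.
\bibitem[Nek06]{Nek} J. Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque 310 (2006).
\bibitem[OAI26]{OAI} OpenAI, \emph{Goldfeld's analytic density conjecture and the $2$-converse for elliptic curves}, preprint, 2026, \url{github.com/openai/math}.
\bibitem[PR12]{PR} B. Poonen and E. Rains, \emph{Random maximal isotropic subspaces and Selmer groups}, J. Amer. Math. Soc. 25 (2012).
\bibitem[Sko09]{Sko09} A. N. Skorobogatov, \emph{Diagonal quartic surfaces}, Oberwolfach Rep. 6 (2009).
\bibitem[SSD05]{SSD} A. N. Skorobogatov and P. Swinnerton-Dyer, \emph{$2$-descent on elliptic curves and rational points on certain Kummer surfaces}, Adv. Math. 198 (2005).
\bibitem[SZ17]{SZ} A. N. Skorobogatov and Yu. G. Zarhin, \emph{Kummer varieties and their Brauer groups}, Pure Appl. Math. Q. 13 (2017).
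\bibitem[Smi26]{Smith} A. Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, II}, J. Amer. Math. Soc. (2026).
\end{thebibliography}
\end{document}
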